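\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\val}{val}

\title{\textbf{Invariant norms in equal characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the group of points of a connected reductive group over a local field $F$ of characteristic $p$, and let $\pi$ be a smooth representation of $G$ over a finite extension of $\mathbb{Q}_p$. If $\pi$ is admissible and carries a $G$-invariant norm, then each of its Hecke modules contains a stable lattice. We prove the converse for all absolutely irreducible representations of $\GL_n(F)$, which answers a question of Dat and Vign\'eras for these groups. For arbitrary $G$ we prove it for all subrepresentations of standard modules, which gives the equal characteristic form of the Breuil--Schneider conjecture for smooth representations. In both cases the norm can be chosen so that the completion of $\pi$ is admissible.
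\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a nonarchimedean local field whose residue field has $q$ elements and characteristic $p$, let $G$ be the group of $F$-points of a connected reductive group, and let $E$ be a finite extension of $\mathbb{Q}_p$ with ring of integers $o$ and residue field $k$. An admissible smooth $E$-linear representation $\pi$ of $G$ is called \emph{integral} if it carries a $G$-invariant norm. It is called \emph{locally integral} if, for every compact open subgroup $J$, the space $\pi^J$ contains a lattice stable under the Hecke algebra $o[J\backslash G/J]$. The unit ball $\pi^\circ$ of an invariant norm provides such lattices, so integral representations are locally integral. We say that the norm is \emph{admissible} if $\pi^\circ\otimes_o k$ is an admissible representation.

Local integrality was studied by Dat \cite{Dat}, who expressed it through inequalities on the exponents of Jacquet modules; their necessity for integrality is due to Emerton \cite{Eme}. Whether every irreducible locally integral representation is integral is an open question, recorded in Vign\'eras' survey \cite{Vig22}. For $\GL_n$ over a $p$-adic field, the same statement for standard modules is, by work of Hu \cite{Hu}, the smooth case of the conjecture of Breuil and Schneider \cite{BS}.

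Most of what is known concerns fields of characteristic zero: see \cite{BB} for $\GL_2(\mathbb{Q}_p)$, \cite{Sor} for the discrete series, \cite{GK} for certain unramified principal series, and \cite{CEG} for the results obtained by patching. Over an arbitrary $F$, the tamely ramified principal series of $\GL_2(F)$ were treated by Vign\'eras \cite{Vig08}; see also \cite{KdS}. When $F$ has characteristic $p$ the question was, to our knowledge, open already for the wildly ramified principal series of $\GL_2(F)$.

To state our result we fix an isomorphism $\overline{E}\cong\bC$. It allows us to form the complex representation $\pi_\bC$ and to speak of $p$-integral complex numbers. For an element $a$ of a maximal split torus of $G$ we put
\[ d(a) := \prod_\beta \max(1,|\beta(a)|_F), \]
where $\beta$ runs over the roots of this torus, counted with multiplicity. This power of $p$ is the size of the orbit $JaJ/J$ of a suitable open pro-$p$ subgroup $J$.

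\begin{theorem}\label{thm:intro}
Let $F$ have characteristic $p$ and let $\pi\neq 0$ be a smooth $E$-linear representation of $G$. Suppose that $G=\GL_n(F)$ and $\pi$ is absolutely irreducible, or that $G$ is arbitrary and $\pi_\bC$ embeds into a standard module. Let $(M,\sigma)$ be the cuspidal support of $\pi_\bC$ and let $\omega_\sigma$ be the central character of $\sigma$. The following are equivalent:
\begin{enumerate}
\item $\pi$ is locally integral;
\item $d(a)\,\omega_\sigma(a)^2$ is $p$-integral for all $a$ in the maximal split central torus of $M$;
\item $\pi$ is integral;
\item $\pi$ carries an admissible invariant norm.
\end{enumerate}
\end{theorem}

There is no restriction on $p$, on the ramification of $G$ or on the depth of $\pi$. Standard modules are recalled in \S\ref{sec:notation}. Their subrepresentations include all irreducible tempered representations, and all irreducible representations that are parabolically induced from supercuspidal ones. We do not settle the question for the remaining irreducible representations of a general $G$, and we prove nothing in characteristic zero. For $\GL_n$ the function $\log d$ is linear on each chamber, so that condition (2) takes the following form.

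\begin{corollary}
Let $F$ have characteristic $p$ and uniformiser $\varpi$, and normalise the $p$-adic valuation by $\val(q)=1$. Let $\pi$ be an absolutely irreducible representation of $\GL_n(F)$ with cuspidal support $\sigma_1\otimes\cdots\otimes\sigma_r$, where $\sigma_i$ is a representation of $\GL_{n_i}(F)$. Then $\pi$ is integral if and only if
\[ \sum_{i\in I}\val\,\omega_{\sigma_i}(\varpi)\ \geq\ -\frac12\sum_{i\in I,\ j\notin I} n_in_j \]
for all $I\subseteq\{1,\ldots,r\}$, with equality for $I=\{1,\ldots,r\}$.
\end{corollary}

As in \cite{Eme} and \cite{Sor}, our norm is the supremum norm on a space of automorphic forms. Cusp forms account for only countably many $\pi$ up to twist, so we use Eisenstein series over a global function field. The way we handle them bears some resemblance to the computation of the mod $p$ Bernstein center by Ardakov and Schneider \cite{AS}. They pass to a Mackey decomposition and remove the unwanted double cosets by the twisted action of a small pro-$p$ group, the decisive fact being that its orbits have $p$-power size. In our setting the orbit size $d(a)$, which makes Eisenstein series grow in the cusps in the archimedean sense, is $p$-adically small and keeps them bounded. Modulo $p$ only the fixed points survive, and this gives admissibility.

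The paper is organised as follows. In \S\ref{sec:local} we prove that (1) implies (2). In \S\ref{sec:cusps} we show that under (2) every automorphic realisation of $\pi$ consists of bounded functions. In \S\ref{sec:fixed} we count fixed points to see that the resulting norm is admissible. In \S\ref{sec:eis} we construct the realisation and deduce Theorem \ref{thm:intro} in the form of Theorem \ref{thm:main}. Two auxiliary facts, which follow quickly from the literature, are proved in \S\ref{sec:app}.

\section{Notation}\label{sec:notation}

From now on $F$ has characteristic $p$, and $G=\bG(F)$. We fix a maximal split torus $S$ and a minimal parabolic subgroup containing it, with set of simple roots $\Delta$. All parabolic and Levi subgroups contain $S$, and we use one letter for such a group and for its $F$-points. For $P=MN$ we write $A_M$ for the maximal split central torus of $M$, $\Delta_P$ for the simple roots of $A_M$ in $N$, $\chi_P$ for the determinant of the action of $P$ on $\Lie N$, and $\delta_P:=|\chi_P|_F$. Normalised induction is denoted by $i_P$, and $V_N$ is the unnormalised module of $N$-coinvariants of $V$. An element $a\in A_M$ is \emph{dominant} if $|\alpha(a)|_F\geq 1$ for all $\alpha\in\Delta_P$; then $d(a)=\delta_P(a)$.

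A positive unramified character of $M$ is \emph{dominant} if it lies in the closed chamber containing $\delta_P$. A \emph{standard module} is a representation $i_P(\tau\otimes\psi)$, where $\tau$ is irreducible, unitary and square-integrable modulo the center, and $\psi$ is unramified with $|\psi|$ dominant. We say that $\pi$ \emph{has cuspidal support} $(M,\sigma)$ if $\pi_\bC$ is nonzero of finite length and each of its irreducible subquotients occurs in $i_P\sigma$, with $\sigma$ irreducible supercuspidal. For the basic theory of Jacquet modules we refer to \cite{Cas}.

By Lemma \ref{lem:model} we may assume that $\bG$ and $S$ are defined over a global field $K$, that $S$ is split over $K$, and that $F=K_v$ for a place $v$. For $\GL_n$ we take the split model. Our parabolic and Levi subgroups, and their $F$-rational characters, are then defined over $K$. Let $\bA$ be the adele ring of $K$ and put $X:=\bG(K)\backslash\bG(\bA)$. For a place $u$ we put $G_u:=\bG(K_u)$ and write $\bA^u$ for the adeles away from $u$. A \emph{level away from $u$} is a compact open subgroup $U^u\subseteq\bG(\bA^u)$ which is a product of local subgroups. Finally, $C^\infty(X,A)$ is the space of $A$-valued functions on $X$ that are right invariant under some open subgroup.

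\section{Locally integral representations}\label{sec:local}

Let $\pi$ have cuspidal support $(M,\sigma)$.

\begin{definition}
We say that $\pi$ has \emph{small slope} if $d(a)\omega_\sigma(a)^2$ is $p$-integral for all $a\in A_M$.
\end{definition}

This depends only on the conjugacy class of $(M,\sigma)$. It will be used in the following way.

\begin{lemma}\label{lem:monic}
Suppose that $\pi$ has small slope. Let $P'=M'N'$ be a parabolic subgroup, possibly $G$, and let $b\in A_{M'}$ be dominant. Then $b$ satisfies a monic polynomial over $o$ on $\pi_{N'}$.
\end{lemma}
\begin{proof}
The representation $\pi_{N'}$ is admissible of finite length, so $b$ has a minimal polynomial over $E$. By the geometric lemma its roots have the form $\delta_{P'}(b)^{1/2}\omega_{\sigma_1}(b)$, where $(M_1,\sigma_1)$ is conjugate to $(M,\sigma)$ and $M_1\subseteq M'$. The square of such a root is $d(b)\omega_{\sigma_1}(b)^2$, which is $p$-integral.
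\end{proof}

The passage from local integrality to a condition on the cuspidal support is in the spirit of \cite{Dat} and \cite{Hu}. Let $\mathfrak{a}_M$ be the real vector space spanned by the lattice $A_M/A_M^0$, where $A_M^0$ is the maximal compact subgroup. A smooth complex character of $A_M$, composed with the $p$-adic valuation, defines a linear form on $\mathfrak{a}_M$. We write $\nu$, $\rho_P$ and $\alpha$ for the forms obtained from $\omega_\sigma$, $\delta_P^{1/2}$ and $|\alpha|_F$, and we fix a Weyl invariant inner product. The next lemma is Emerton's condition \cite{Eme}.

\begin{lemma}\label{lem:emerton}
Suppose that $\pi$ is locally integral and that an irreducible subrepresentation $\pi'$ of $\pi_\bC$ embeds into $i_P\sigma$. Then $\rho_P-\nu\in\sum_{\alpha\in\Delta_P}\mathbb{R}_{\geq0}\,\alpha$.
\end{lemma}
\begin{proof}
Choose a compact open subgroup $J$ with an Iwahori decomposition relative to $P$ and with $\sigma^{J\cap M}\neq0$. Let $b\in A_M$ be strictly dominant and put $a:=b^{-m}$ with $m$ large. By Frobenius reciprocity and \cite[\S\S3.3, 4.1]{Cas} there is a surjection $\pi'^J\to(\delta_P^{1/2}\sigma)^{J\cap M}$ under which the operator $[JaJ]$ becomes $\delta_P(a)^{-1}a$. So $\delta_P(a)^{-1/2}\omega_\sigma(a)$ is an eigenvalue of $[JaJ]$ on $\pi^J_\bC$, and is therefore $p$-integral. This says that $(\rho_P-\nu)(b)\geq0$. Hence $\rho_P-\nu$ is nonnegative on the whole dominant cone.
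\end{proof}

\begin{proposition}\label{prop:slope}
If $\pi$ is locally integral then it has small slope.
\end{proposition}
\begin{proof}
Fix an irreducible $\pi'\subseteq\pi_\bC$. After conjugating $(M,\sigma)$, the set of parabolic subgroups $P$ with Levi $M$ such that $\pi'$ embeds into $i_P\sigma$ is nonempty. Choose $P$ in this set with $(\nu,\rho_P)$ maximal. We claim that
\begin{equation}\label{f:dom}
(\nu+\rho_P,\alpha)\geq0\qquad\text{for all }\alpha\in\Delta_P.
\end{equation}
Let $L\supset M$ be the Levi subgroup attached to $\alpha$ and let $P'$ be the parabolic subgroup adjacent to $P$ along $\alpha$. Then $\rho_P-\rho_{P'}$ is a positive multiple of $\alpha$ and $\rho_P+\rho_{P'}$ is orthogonal to $\alpha$. In particular $(\rho_P,\alpha)>0$, and we may assume that $(\nu,\alpha)<0$. Then $(\nu,\rho_{P'})>(\nu,\rho_P)$, so $i_P\sigma\not\cong i_{P'}\sigma$. By induction in stages the representations $i_{P\cap L}\sigma$ and $i_{P'\cap L}\sigma$ of $L$ are not isomorphic. They have the same composition factors, so they are reducible. Lemma \ref{lem:red} now gives $|(\nu,\alpha)|\leq(\rho_P,\alpha)$, which proves \eqref{f:dom}.

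By \eqref{f:dom} and Lemma \ref{lem:emerton}, the point $\nu+\rho_P$ lies in the polytope
\[ \Big\{x=2\rho_P-\sum_{\alpha\in\Delta_P}c_\alpha\alpha\ :\ c_\alpha\geq0\text{ and }(x,\alpha)\geq0\text{ for all }\alpha\in\Delta_P\Big\}. \]
It is bounded, because the basis $\Delta_P$ is obtuse and so each such $x$ has nonnegative coordinates. If $c_\alpha=0$ then $(x,\alpha)\geq(2\rho_P,\alpha)>0$. At a vertex, therefore, exactly one of the two inequalities indexed by $\alpha$ is an equality, for every $\alpha$. So a vertex is the orthogonal projection of $2\rho_P$ onto $I^\perp$ for some $I\subseteq\Delta_P$. This projection is $2\rho_Q$, where $Q=M_QN_Q\supseteq P$ corresponds to $I$. Moreover $2\rho_Q-\rho_P=\rho_{P''}$, where $P''=(\overline{P}\cap M_Q)N_Q$ and $\overline P$ is opposite to $P$.

Thus $\nu$ is a convex combination of forms $\rho_{P''}$ with $P''$ of Levi $M$. For each of these and each $a\in A_M$, the number $d(a)\delta_{P''}(a)$ is a nonnegative power of $q$. Hence $\val d(a)+2\nu(a)\geq0$.
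\end{proof}

\section{Automorphic forms in the cusps}\label{sec:cusps}

In this section $u$ is any place of $K$, with uniformiser $\varpi_u$, and $U^u$ is a level away from $u$. Let $\Lambda_u:=\{\lambda(\varpi_u):\lambda\in X_*(S)\}$. Let $\Lambda_u^0$ be its subgroup of elements central in $G_u$, and let $\Lambda_u^+$ consist of those $a$ with $|\alpha(a)|\geq1$ for all $\alpha\in\Delta$. Harder's reduction theory (\cite{Har69}, \cite[I.2.1]{MW95}) provides a compact set $C\subseteq\bG(\bA)$ with
\begin{equation}\label{f:siegel}
\bG(\bA)=\bG(K)\,\Lambda_u^+\,C.
\end{equation}
For $\alpha\in\Delta$ let $P_\alpha=M_\alpha N_\alpha$ be the maximal standard parabolic subgroup with $\alpha$ occurring in $N_\alpha$. Choose $b_\alpha\in\Lambda_u^+$ central in $M_\alpha(K_u)$ with $|\alpha(b_\alpha)|>1$.

Let $R$ be a commutative ring, $A$ an $R$-module and $V$ a smooth $R[G_u]$-module. A \emph{realisation} of $V$ is an $R[G_u]$-linear map $j:V\to C^\infty(X,A)^{U^u}$. The following is a variant of Harder's argument for the compact support of cusp forms \cite{Har74} which needs no Haar measure.

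\begin{lemma}\label{lem:cusp}
Let $\alpha\in\Delta$ and $y\in\bG(\bA^u)$, and let $x\in V$ have image zero in $V_{N_\alpha(K_u)}$. There is a constant $c$ such that $j(ax)(y)=0$ for all realisations $j$ and all $a\in\Lambda_u^+$ with $|\alpha(a)|\geq c$.
\end{lemma}
\begin{proof}
We may assume that $x=nx'-x'$ with $n\in N_\alpha(K_u)$. Let $\Gamma$ be the image in $N_\alpha(K_u)$ of $N_\alpha(K)\cap(G_u\times yU^uy^{-1})$. The map $\ell:=j(-)(y):V\to A$ is $\Gamma$-invariant. Since $N_\alpha(K)\backslash N_\alpha(\bA)$ is compact, $N_\alpha(K_u)=\Gamma D$ with $D$ compact. Every root $\beta$ in $N_\alpha$ satisfies $|\beta(a)|\geq|\alpha(a)|$, so $a^{-1}Da$ fixes $x'$ once $|\alpha(a)|$ is large. Writing $ana^{-1}=\gamma n'$ with $\gamma\in\Gamma$ and $n'\in D$, we then get $\ell(anx')=\ell(n'ax')=\ell(ax')$.
\end{proof}

\begin{proposition}\label{prop:recursion}
Suppose that each element of $\Lambda_u^0$ satisfies a monic polynomial over $R$ on $V$, and that each $b_\alpha$ satisfies a monic polynomial $Q_\alpha$ over $R$ on $V_{N_\alpha(K_u)}$. For every $x\in V$ there is a finite set $\Xi\subseteq X$ such that, for every realisation $j$, all values of $j(x)$ lie in the $R$-span of its values on $\Xi$.
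\end{proposition}
\begin{proof}
For $\mathbf{n}\in\mathbb{N}^\Delta$ put $b^{\mathbf n}:=\prod b_\alpha^{n_\alpha}$. Finitely many translates of $\Lambda_u^0\cdot\{b^{\mathbf n}\}$ cover $\Lambda_u^+$. By \eqref{f:siegel} and the smoothness of $x$ there are therefore finitely many pairs $(g,y)\in G_u\times\bG(\bA^u)$, independent of $j$, such that every value of $j(x)$ has the form
\[ j(x)(b^{\mathbf n}zgy)=j(b^{\mathbf n}zgx)(y)\qquad\text{with }z\in\Lambda_u^0. \]
By the first hypothesis, the $R$-span of $\Lambda_u^0gx$ is generated by finitely many of the vectors $zgx$. So it suffices to consider the function $\Phi(\mathbf n):=j(b^{\mathbf n}x')(y)$ for one vector $x'=zgx$.

Apply Lemma \ref{lem:cusp} to $Q_\alpha(b_\alpha)x'$. We find an $m$, independent of $j$, such that in the region $n_\alpha\geq m$ the function $\Phi$ satisfies the linear recurrence in $n_\alpha$ with characteristic polynomial $Q_\alpha$. These polynomials are monic. By induction on $\sum n_\alpha$, every value of $\Phi$ is an $R$-linear combination of its values on the finite set where $n_\alpha<m+\deg Q_\alpha$ for all $\alpha$.
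\end{proof}

\begin{corollary}\label{cor:bounded}
Suppose that $\pi$ has small slope, and let $U^v$ be a level away from $v$. Then
\[ W:=\Hom_G\big(\pi,C^\infty(X,E)^{U^v}\big) \]
is finite dimensional, and $j(x)$ is a bounded function for all $j\in W$ and $x\in\pi$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:monic} we may apply Prop.\ \ref{prop:recursion} with $u=v$, $R=o$ and $A=E$. This gives boundedness. Since $\pi$ is finitely generated, it also shows that $j$ is determined by finitely many values.
\end{proof}

\section{Fixed points and admissibility}\label{sec:fixed}

We keep $U^v$ and choose a maximal $K$-torus $T\supseteq S$. There are infinitely many places $u\neq v$ at which $T$ splits and the component $U$ of $U^v$ is the hyperspecial subgroup of a vertex in the apartment of $T$. Fix one of them. In this section $T$, $M_\alpha$ and $N_\alpha$ denote groups of $K_u$-points. Choose a Borel subgroup $TN_0$ of $G_u$ inside the minimal parabolic subgroup of \S\ref{sec:notation}, and call $t\in T$ dominant if $|\beta(t)|\geq1$ for all its simple roots $\beta$. The elements $b_\alpha\in\Lambda_u$ are dominant.

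A function $h\in\mathbb{F}_p[U\backslash G_u/U]$ defines the endomorphism $[g]\mapsto\sum_{g'U}h(g')[gg']$ of the permutation module $\mathbb{F}_p[G_u/U]$. We put
\[ \mathcal{S}(h)(t):=\sum_{gU\subseteq N_0tU}h(g)\qquad\text{for }t\in T/(T\cap U). \]
The next two lemmas are part of Herzig's Satake isomorphism \cite{Her}. We include the proofs, since the first is exactly the orbit count of \cite[\S5]{AS}.

\begin{lemma}\label{lem:fixed}
$\mathcal{S}(h)$ is supported on dominant elements.
\end{lemma}
\begin{proof}
The pro-$p$ group $\Gamma:=N_0\cap U$ acts on $N_0tU/U$ and preserves $h$. An orbit with more than one element has size divisible by $p$, and contributes zero to $\mathcal{S}(h)(t)$. If $ntU$ is a fixed point then $n^{-1}\Gamma n\subseteq t\Gamma t^{-1}$. Applying the homomorphism from $N_0$ onto the root group of a simple root $\beta$, we obtain $|\beta(t)|\geq1$.
\end{proof}

\begin{lemma}\label{lem:shift}
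For each $\alpha\in\Delta$ there is an $h_\alpha\in\mathbb{F}_p[U\backslash G_u/U]$ which acts on $\mathbb{F}_p[G_u/U]_{N_\alpha}$ as $b_\alpha$.
\end{lemma}
\begin{proof}
Let $t$ be dominant. By \cite[4.4.4]{BT} we have $UtU\cap N_0tU=tU$, and $UtU$ meets $N_0t'U$ only if $t'\leq t$ in the dominance order. Only finitely many dominant classes lie below $t$. With Lemma \ref{lem:fixed} it follows that $\mathcal S$ is a bijection onto the finitely supported functions on the dominant classes. Let $\mathcal S(h_\alpha)$ be the characteristic function of the class of $b_\alpha$.

Put $U_\alpha:=M_\alpha\cap U$. The module of coinvariants is $\mathbb{F}_p[M_\alpha/U_\alpha]$, and $h_\alpha$ acts on it through some $h'\in\mathbb{F}_p[U_\alpha\backslash M_\alpha/U_\alpha]$. The analogue of $\mathcal S$ for $M_\alpha$ is injective. It sends both $h'$ and the characteristic function of $b_\alpha U_\alpha$ to $\mathcal S(h_\alpha)$, so these two functions are equal.
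\end{proof}

\begin{proposition}\label{prop:norm}
Suppose that $\pi$ has small slope and that $\pi_\bC$ embeds into $C^\infty(X,\bC)^{U^v}$. Then $\pi$ carries an admissible invariant norm.
\end{proposition}
\begin{proof}
Composing the embedding with $E$-linear forms $\bC\to E$, we see that the elements of $W$ have no common kernel. Let $j_1,\ldots,j_r$ be a basis of $W$. By Cor.\ \ref{cor:bounded},
\[ \|x\|:=\max_i\,\sup_{g\in X}|j_i(x)(g)|_E \]
is a $G$-invariant norm on $\pi$. Reduction of the $j_i$ embeds $\pi^\circ\otimes_ok$ into $r$ copies of $C^\infty(X,k)^{U^v}$.

The ring $\mathbb{Z}[U\backslash G_u/U]$ acts on $W$. It preserves the lattice of those $j$ which send a fixed finite generating set of $\pi$ to $o$-valued functions. So the characteristic polynomial of each of its elements lies over $o$. Reducing, we find for each $h\in\mathbb{F}_p[U\backslash G_u/U]$ a monic polynomial $Q_h$ over $k$ such that $Q_h(h)$ kills the $r$ components of every vector in $\pi^\circ\otimes_ok$.

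Let $V$ be the quotient of $k[G_u/U]$ by the images of all the $Q_h(h)$, and let $x\in V$ be the class of $[1]$. Elements of $\Lambda_u^0$ act as Hecke operators, so by Lemma \ref{lem:shift} the module $V$ satisfies the hypotheses of Prop.\ \ref{prop:recursion} with $R=k$. Let $J\subseteq G$ be a compact open subgroup and write $JU^v=U\times U^u$. Every component of a $J$-fixed vector of $\pi^\circ\otimes_ok$ has the form $j(x)$ for a realisation $j:V\to C^\infty(X,k)^{U^u}$. It is therefore determined by its values on a fixed finite set. Hence $(\pi^\circ\otimes_ok)^J$ is finite dimensional.
\end{proof}

\section{Twisted Eisenstein series}\label{sec:eis}

It remains to find the embedding. We need a subrepresentation, because norms do not pass to quotients. All functions in this section are complex valued.

Fix a standard parabolic subgroup $P=MN$ and put $Y:=N(\bA)M(K)\backslash\bG(\bA)$. Let $\bK=\prod\bK_u$ be a maximal compact subgroup of $\bG(\bA)$ in good position, as in \cite[I.1.4]{MW95}. For a function $\phi$ on $Y$ we write
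\[ \Eis(\phi)(g):=\sum_{\gamma\in P(K)\backslash\bG(K)}\phi(\gamma g) \]
whenever this converges absolutely. If $\phi$ has compact support then so does $\Eis(\phi)$. Adelic quotients of unipotent groups are given volume one.

We remove the nontrivial double cosets by a highly ramified twist at an auxiliary place $w\neq v$. Such twists were used by Kim and Shahidi \cite{KS} to exclude poles of cuspidal Eisenstein series.

\begin{lemma}\label{lem:mackey}
Let $U_w\subseteq G_w$ be a compact open subgroup. There is a character $\eta$ of $P(\bA)$ of finite order, trivial on $N(\bA)P(K)P(F)$, with the following property. If $\varepsilon$ is a smooth function on $\bG(\bA)$ with $\varepsilon(p'g)=\eta(p')\varepsilon(g)$ for all $p'\in P(\bA)$, then
\begin{equation}\label{f:isometry}
\langle\Eis(\varepsilon\phi),\Eis(\varepsilon\phi')\rangle_X=\langle\varepsilon\phi,\varepsilon\phi'\rangle_Y
\end{equation}
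for all right $U_w$-invariant $\phi,\phi'\in C_c^\infty(Y)$.
\end{lemma}
\begin{proof}
We take $\eta=\eta_0\circ\chi_P$, with $\eta_0$ a character of the profinite group $K^\times F^\times\backslash\bA^\times$ to be chosen. Let $\gamma$ run over representatives of $P(K)\backslash\bG(K)/P(K)$ which normalise $S$. The group $P_\gamma:=P\cap\gamma^{-1}P\gamma$ has Levi subgroup $M_\gamma:=M\cap\gamma^{-1}M\gamma$; let $N_\gamma$ be its unipotent radical. Unfolding shows that the left side of \eqref{f:isometry} is the sum of the terms
\[ B_\gamma:=\int_{P_\gamma(K)\backslash\bG(\bA)}(\varepsilon\phi)(\gamma g)\,\overline{(\varepsilon\phi')(g)}\,dg. \]
The trivial double coset gives the right side. Let $\gamma\notin P(K)$.

\textit{Step 1:} Let $\Phi$ and $\Phi'$ be the left averages of $\phi(\gamma\,\cdot)$ and $\phi'$ over $N_\gamma(K)\backslash N_\gamma(\bA)$. The group $N_\gamma$ is the product of its normal subgroups $N_\gamma\cap\gamma^{-1}N\gamma$ and $N_\gamma\cap N$, and our two functions are left invariant under the adelic points of the first and of the second respectively. So the average of their product is the product of their averages, and
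\[ B_\gamma=\int_{N_\gamma(\bA)M_\gamma(K)\backslash\bG(\bA)}\varepsilon(\gamma g)\overline{\varepsilon(g)}\,\Phi(g)\overline{\Phi'(g)}\,dg. \]

\textit{Step 2:} The function $\Phi'$ is left invariant under the adelic points of the unipotent radical of the parabolic subgroup $P_\gamma N$, whose Levi subgroup is $M_\gamma$. Let $t\in A_{M_\gamma}(K_w)$. For $g=p'\kappa$ with $p'\in(P_\gamma N)(\bA)$ and $\kappa\in\bK$ we get $\Phi'(tg)=\Phi'(g\kappa^{-1}t\kappa)$. Hence $\Phi'(tg)=\Phi'(g)$ for all $t$ in a compact open subgroup $T_\gamma\subseteq A_{M_\gamma}(K_w)$ depending only on $U_w$ and $\gamma$. By symmetry, after shrinking $T_\gamma$, the same holds for $\Phi$. The substitution $g\mapsto tg$ preserves the measure, and gives
\[ B_\gamma=\eta_0(\chi_\gamma(t))\,B_\gamma\quad\text{for }t\in T_\gamma,\qquad\text{where }\chi_\gamma(t):=\chi_P(\gamma t\gamma^{-1})\chi_P(t)^{-1}. \]

\textit{Step 3:} The stabiliser of $\chi_P|_S$ in the relative Weyl group is the Weyl group of $M$. So $\chi_\gamma$ is a nontrivial $K$-rational character of $M_\gamma$, and is therefore nontrivial on $A_{M_\gamma}$. Choose $t_\gamma\in T_\gamma$ such that $\chi_\gamma(t_\gamma)\in K_w^\times$ has infinite order. Note that $K_w^\times$ injects into $K^\times F^\times\backslash\bA^\times$. If $r$ is the number of double cosets, this group has a finite quotient in which every $\chi_\gamma(t_\gamma)$ has order greater than $r$. The characters of this quotient which kill a given $\chi_\gamma(t_\gamma)$ form a subgroup of index greater than $r$. Hence some character $\eta_0$ kills none of them, and then $B_\gamma=0$ for all $\gamma\notin P(K)$.
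\end{proof}

\begin{definition}
An irreducible unitary representation $\tau$ of $M$ is \emph{automorphic} if some unitary unramified twist of it is the component at $v$ of an irreducible space of automorphic forms on $M(K)\backslash M(\bA)$ which have a unitary central character and are square-integrable modulo the center.
\end{definition}

\begin{example}\label{ex:aut}
(a) Every $\tau$ which is square-integrable modulo the center is automorphic. After a twist its central character has finite order, and then it is a local component of a cuspidal representation by Beuzart-Plessis' appendix to \cite{GHS}. For supercuspidal $\tau$ see also \cite{GL}.

(b) Let $\sigma$ be a unitary supercuspidal representation of $\GL_m(F)$. The Langlands quotient $Z(\sigma,l)$ of $\sigma|\det|^{(l-1)/2}\times\cdots\times\sigma|\det|^{-(l-1)/2}$ is automorphic for $\GL_{ml}$. It is the component at $v$ of the residual representation attached in \cite{MW89} to a cuspidal representation with component $\sigma$.
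\end{example}

Let $\mathcal{L}:=M(\bA)/M(\bA)^1$, a lattice, and let $H:Y\to\mathcal L$ be the right $\bK$-invariant extension of the quotient map. Put $\Psi:=\Hom(\mathcal L,\bC^\times)$, and let $\Psi_{>}$, resp.\ $\Psi_{\geq}$, consist of those $z$ for which $|z|$ is strictly dominant, resp.\ dominant. We use the following facts about an automorphic form $f$ on $Y$ and a point $g\in X$; see \cite[Thm.\ 2.3]{BL}, and \cite[II.1, IV.1]{MW95} for cuspidal $f$. The series $\Eis(z^Hf)(g)$ converges absolutely when $|z|$ is sufficiently dominant. It extends to a rational function on $\Psi$, whose poles lie along root hyperplanes. In other words, each component of its polar divisor has the form $\{z:z^\beta=c\}$, where $\beta\in\mathcal L$ is primitive and is a positive multiple of the coroot of a root of $A_M$ in $N$.

\begin{proposition}\label{prop:embed}
Let $\tau$ be automorphic and let $\psi$ be an unramified character of $M$ with $|\psi|$ dominant. Then $i_P(\tau\otimes\psi)$ embeds into $C^\infty(X,\bC)^{U^v}$ for some level $U^v$.
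\end{proposition}
\begin{proof}
We absorb the unitary twist into $\psi$. Then there is an $M$-equivariant embedding $\theta$ of $\tau$ into a space of automorphic forms as in the definition, with image fixed by an open subgroup of $M(\bA^v)$. Choose a level $U_0^v\subseteq\bK$ such that the projection of $U_0^v\cap P(\bA)$ to $M(\bA)$ lies in this subgroup. The image of $M$ in $\mathcal L$ has finite index, so $\psi$ is the restriction of some $z_0\in\Psi_\geq$.

We realise all the $i_P(\tau\otimes z|_M)$ on the same space of functions on $\bK_v$. For $x$ in this space let $f=f_x$ be the function on $Y$ supported on $P(\bA)\bK_vU_0^v$ and given by
\[ f(nm\kappa y):=|\chi_P(m)|_\bA^{1/2}\,\theta(x(\kappa))(m)\qquad(\kappa\in\bK_v,\ y\in U_0^v). \]
The map $x\mapsto z^Hf_x$ is $G$-equivariant on $i_P(\tau\otimes z|_M)$. Apply Lemma \ref{lem:mackey} to the component $U_w$ of $U_0^v$. As $\eta$ is trivial on $P(F)$, we can choose $\varepsilon$ to be right $G$-invariant with $\varepsilon(1)=1$ and $|\varepsilon|\leq1$. Let $U^v\subseteq U^v_0$ be a level fixing $\varepsilon$. The function $\varepsilon f$ is an automorphic form on $Y$, and we put $\mathcal E(x,z):=\Eis(z^H\varepsilon f)$.

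\textit{Step 1: Orthogonality.} For $\mu\in\mathcal L$ let $f_\mu$ be the restriction of $f$ to $H^{-1}(\mu)$, extended by zero, and let $e_\mu:=\Eis(\varepsilon f_\mu)$. In the range of absolute convergence we have
\begin{equation}\label{f:series}
\mathcal E(x,z)(g)=\sum_\mu e_\mu(g)z^\mu.
\end{equation}
The $f_\mu$ lie in $L^2(Y)$. Their norms are bounded, because $A_M(\bA)$ acts on the image of $\theta$ by a unitary character and has image of finite index in $\mathcal L$. Truncate $f_\mu$ along an exhaustion of $Y$ by compact open $\bK$-invariant sets. The corresponding series tend to $e_\mu$ pointwise, and they form a Cauchy sequence in $L^2(X)$ by \eqref{f:isometry}. So \eqref{f:isometry} remains true when either function is one of the $f_\mu$. In particular the $e_\mu$ are pairwise orthogonal and of bounded norm. They are fixed by one compact open subgroup, and evaluation at $g$ is continuous on its fixed vectors in $L^2(X)$. Bessel's inequality gives $\sum_\mu|e_\mu(g)|^2<\infty$.

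\textit{Step 2: There are no poles in $\Psi_\geq$.} Fix $g$. For each dominant rational character $\lambda$ of $M$, the number $\langle\lambda,H(\gamma g)\rangle$ is bounded above for $\gamma\in\bG(K)$. This follows from the product formula, applied to a $P$-eigenvector whose weight is a positive multiple of $\lambda$. So the $\mu$ with $e_\mu(g)\neq0$ lie in a translate of the cone spanned by the negative coroots. By Step 1 the series \eqref{f:series} therefore converges locally uniformly on $\Psi_>$, and $\mathcal E(x,z)(g)$ is regular there. Let $\Psi_1$ be the compact torus of unitary characters. By Parseval's identity the $L^2$-norm of this function on the coset $|\chi_P|_\bA^s\Psi_1$ stays bounded as $s\to0^+$. By Fatou's lemma it is square-integrable on $\Psi_1$.

Suppose that a polar component $D=\{z^\beta=c\}$ meets $\Psi_\geq$. Then $|c|\geq1$. If $|c|>1$ then $D$ meets $\Psi_>$, which is impossible. If $|c|=1$ then $D\cap\Psi_1$ is Zariski dense in $D$ and has real codimension one in $\Psi_1$. Near a general point of it our function is not square-integrable on $\Psi_1$, which is again impossible.

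\textit{Step 3: Injectivity.} By Step 2 and analytic continuation, $x\mapsto\mathcal E(x,z_0)$ is a $G$-equivariant map $i_P(\tau\otimes\psi)\to C^\infty(X,\bC)^{U^v}$. For right $U_w$-invariant $\phi\in C_c^\infty(Y)$, Step 1 and \eqref{f:series} give
\[ \langle\mathcal E(x,z),\Eis(\varepsilon\phi)\rangle_X=\langle z^H\varepsilon f,\varepsilon\phi\rangle_Y \]
in the range of convergence. Both sides are finite sums, so the identity persists at $z_0$. Suppose that $\mathcal E(x,z_0)=0$. Taking for $\phi$ the truncations of $z_0^Hf$, we find that $\varepsilon f=0$. But $\varepsilon$ has no zero on $P(\bA)\bK_v$, so $x=0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\pi\neq0$ be a smooth $E$-linear representation of $G$ such that $\pi_\bC$ embeds into $i_P(\tau\otimes\psi)$, with $\tau$ automorphic and $|\psi|$ dominant. Then conditions (1)--(4) of Theorem \ref{thm:intro} are equivalent. The assumption holds in both cases of Theorem \ref{thm:intro}.
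\end{theorem}
\begin{proof}
Since $\tau$ is irreducible, $\pi$ is admissible and has a cuspidal support. The implications $(4)\Rightarrow(3)\Rightarrow(1)$ are clear, and $(1)\Rightarrow(2)$ is Prop.\ \ref{prop:slope}. After conjugation $P$ is standard, and then $(2)\Rightarrow(4)$ follows from Prop.\ \ref{prop:embed} and Prop.\ \ref{prop:norm}.

Standard modules satisfy the assumption by Example \ref{ex:aut}(a). By Zelevinsky's classification \cite[Thm.\ 6.1]{Zel}, every irreducible complex representation of $\GL_n(F)$ embeds into a product
\[ Z(\sigma_1,l_1)|\det|^{s_1}\times\cdots\times Z(\sigma_r,l_r)|\det|^{s_r} \]
with real $s_i$, where the segments may be put in any order in which none precedes a later one. The order $s_1\geq\cdots\geq s_r$ is of this kind, and it makes the inducing character dominant. So Example \ref{ex:aut}(b) applies.
\end{proof}

\section{Appendix: Reducibility points and global models}\label{sec:app}

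We use the notation of \S\ref{sec:local}. For $\GL_n$ the first lemma is immediate from the known reducibility of $\sigma_1\times\sigma_2$; see \cite{Zel}.

\begin{lemma}\label{lem:red}
Let $\alpha\in\Delta_P$ and let $L\supset M$ be the Levi subgroup attached to $\alpha$. If the representation $i_{P\cap L}\sigma$ of $L$ is reducible then $|(\nu,\alpha)|\leq(\rho_P,\alpha)$.
\end{lemma}
\begin{proof}
Put $\delta:=\delta_{P\cap L}$. Twisting by a character of $L$ does not change $(\nu,\alpha)$, so we may assume that $\sigma=\sigma_0\otimes\delta^{s/2}$ with $\sigma_0$ unitary and $s$ real. By the results of Harish-Chandra and Silberger (\cite[\S5.4]{Sil79}, \cite{Sil80}), reducibility has the following consequences. The class of $\sigma_0$ is fixed by an element of the normaliser of $M$ in $L$ which is not in $M$. The only real points of reducibility are $\pm s$. If $s\neq0$, then $i_{P\cap L}(\sigma_0\otimes\delta^{|s|/2})$ has a square-integrable subrepresentation, and its Langlands quotient lies at the end of a complementary series and so is unitary.

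The above element inverts the one-dimensional subtorus of $A_M$ contained in the derived group of $L$. For $b$ in this torus we thus have $\omega_\sigma(b)^2=\delta(b)^s$. If $s$ is rational, then a power of this identity gives $(\nu,\alpha)=s(\rho_P,\alpha)$. It remains to show that $s\in\mathbb{Q}\cap[-1,1]$, and we may assume that $s\neq0$.

The Langlands quotient has Jacquet module $\sigma_0\otimes\delta^{(1-|s|)/2}$ and bounded matrix coefficients. Hence $|s|\leq1$ by \cite[\S4]{Cas}.

For the rationality we use the semisimple parameters of Genestier and Lafforgue \cite{GeL}, which are compatible with twisting and with normalised parabolic induction. By \cite[Thms.\ 1.1, 1.2]{GHS}, the parameter of a tempered representation is the semisimplification of a tempered $L$-parameter. So in any algebraic representation of the $L$-group its Frobenius eigenvalues have absolute values in $q^{\mathbb{Z}/2}$. Apply this to $\sigma_0$ and to the square-integrable subrepresentation, letting both parameters act on the Lie algebra of the dual group of $L$. Up to conjugacy the two Frobenius elements differ by the value at $q^{\pm s/2}$ of the cocharacter dual to $\chi_{P\cap L}$. This cocharacter is central in the $L$-group of $M$ and has a nonzero weight $m$ on that Lie algebra. Therefore $ms\in\mathbb{Z}$.
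\end{proof}

The second lemma is well known; compare \cite{GL}.

\begin{lemma}\label{lem:model}
There are a global field $K$, a place $v$ with $K_v=F$, and a model of $\bG$ over $K$ whose $K$-rank equals the $F$-rank of $\bG$.
\end{lemma}
\begin{proof}
The field $F=\mathbb{F}_q((t))$ is separable over $K_0:=\mathbb{F}_q(t)$. The pair $(\bG,S)$ descends to a reductive group scheme $\mathcal G$ with a split subtorus over the spectrum $Z$ of a finitely generated $K_0$-subalgebra of $F$. After shrinking, $Z$ is \'etale over an affine space over $K_0$. The scheme of isomorphisms between $\mathcal G_F$ and the constant group $\bG$ is smooth over $Z_F$ by \cite[XXIV, 1.9]{SGA3}. Hence the points $z\in Z(F)$ with $\mathcal G_z\cong\bG$ form a nonempty open set in the valuation topology. By the inverse function theorem one of them has its coordinates in $K_0$. Its residue field $K\subseteq F$ is finite over $K_0$ and dense in $F$, and the fibre of $\mathcal G$ over $K$ is the required model.
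\end{proof}

\begin{thebibliography}{MW95}
\bibitem[AS]{AS} K. Ardakov, P. Schneider, \emph{The Bernstein center in natural characteristic}, arXiv preprint (2021).
\bibitem[BB]{BB} L. Berger, C. Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\mathbb{Q}_p)$}, Ast\'erisque 330 (2010).
\bibitem[BL]{BL} J. Bernstein, E. Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. 37 (2024).
\bibitem[BS]{BS} C. Breuil, P. Schneider, \emph{First steps towards $p$-adic Langlands functoriality}, J. reine angew. Math. 610 (2007).
\bibitem[BT]{BT} F. Bruhat, J. Tits, \emph{Groupes r\'eductifs sur un corps local I}, Publ. Math. IH\'ES 41 (1972).
\bibitem[Cas]{Cas} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes (1995).
\bibitem[CEG+]{CEG} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\={u}nas, S. W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Cambridge J. Math. 4 (2016).
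\bibitem[Dat]{Dat} J.-F. Dat, \emph{Repr\'esentations lisses $p$-temp\'er\'ees des groupes $p$-adiques}, Amer. J. Math. 131 (2009).
\bibitem[Eme]{Eme} M. Emerton, \emph{$p$-adic $L$-functions and unitary completions of representations of $p$-adic reductive groups}, Duke Math. J. 130 (2005).
\bibitem[GHS]{GHS} W. T. Gan, M. Harris, W. Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R. Beuzart-Plessis, Forum Math. Pi 12 (2024).
\bibitem[GL]{GL} W. T. Gan, L. Lomel\'i, \emph{Globalization of supercuspidal representations over function fields and applications}, J. Eur. Math. Soc. 20 (2018).
\bibitem[GeL]{GeL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.
\bibitem[GK]{GK} E. Grosse-Kl\"onne, \emph{On the universal module of $p$-adic spherical Hecke algebras}, Amer. J. Math. 136 (2014).
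\bibitem[Har69]{Har69} G. Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. 7 (1969).
\bibitem[Har74]{Har74} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).
\bibitem[Her]{Her} F. Herzig, \emph{A Satake isomorphism in characteristic $p$}, Compos. Math. 147 (2011).
\bibitem[Hu]{Hu} Y. Hu, \emph{Normes invariantes et existence de filtrations admissibles}, J. reine angew. Math. 634 (2009).
\bibitem[KdS]{KdS} D. Kazhdan, E. de Shalit, \emph{Kirillov models and integral structures in $p$-adic smooth representations of $\GL_2(F)$}, J. Algebra 353 (2012).
\bibitem[KS]{KS} H. Kim, F. Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Ann. of Math. 155 (2002).
\bibitem[MW89]{MW89} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup. 22 (1989).
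\bibitem[MW95]{MW95} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press (1995).
\bibitem[SGA3]{SGA3} M. Demazure, A. Grothendieck, \emph{Sch\'emas en groupes III}, Lecture Notes in Math. 153 (1970).
\bibitem[Sil79]{Sil79} A. Silberger, \emph{Introduction to harmonic analysis on reductive $p$-adic groups}, Princeton Univ. Press (1979).
\bibitem[Sil80]{Sil80} A. Silberger, \emph{Special representations of reductive $p$-adic groups are not integrable}, Ann. of Math. 111 (1980).
\bibitem[Sor]{Sor} C. Sorensen, \emph{A proof of the Breuil--Schneider conjecture in the indecomposable case}, Ann. of Math. 177 (2013).
\bibitem[Vig08]{Vig08} M.-F. Vign\'eras, \emph{A criterion for integral structures and coefficient systems on the tree of $\mathrm{PGL}(2,F)$}, Pure Appl. Math. Q. 4 (2008).
\bibitem[Vig22]{Vig22} M.-F. Vign\'eras, \emph{Representations of $p$-adic groups over coefficient rings}, arXiv:2205.02019.
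\bibitem[Zel]{Zel} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup. 13 (1980).
\end{thebibliography}

\end{document}
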